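# Noisy linear inverse problems under arbitrary constraints: exact risk asymptotics without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Gaussian measurement model $Y=X\mu_0+\xi\in\mathbb R^m$, the risk of least squares over a convex set is determined by the Gaussian sequence model. We prove a counterpart for arbitrary bounded constraint sets. It rests on an exact form of Gordon's theorem. For every subset $T$ of the unit ball, in any dimension, we compute the restricted minimum singular value $\inf_{t\in T}\|Gt\|$ of a Gaussian matrix up to an error $o(\sqrt m)$ that is uniform in $T$. The answer is a Parisi-type formula, in which the Gaussian width is replaced by a family of widths that penalize the unpredictability of the maximizer. As applications we obtain scalar formulas for best subset selection and finite-alphabet least squares in the proportional regime, and for the Euclidean discrepancy of a Gaussian matrix. The proof uses neither product structure nor ultrametricity.

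## 1. Introduction

### 1.1. Overview

Let
$$Y=X\mu_0+\xi, \tag{1.1}$$
where $X\in\mathbb R^{m\times n}$ has independent $\mathcal N(0,1)$ entries. The noise $\xi$ is independent of $X$ and has i.i.d. centered coordinates of variance $\sigma^2$. Given $K\subset\mathbb R^n$, the constrained least squares estimator (LSE) $\hat\mu$ minimizes $\|Y-X\mu\|$ over $K$.

For closed convex $K\ni\mu_0$, Han [Han23] proved, under mild non-degeneracy conditions, that $\|\hat\mu-\mu_0\|$ is asymptotic to the solution $r$ of
$$\mathbb E\Big\|\Pi_K\Big(\mu_0+\sqrt{(\sigma^2+r^2)/m}\;h\Big)-\mu_0\Big\|^2=r^2,\qquad h\sim\mathcal N(0,I_n). \tag{1.2}$$
Here $\Pi_K$ is the projection onto $K$, and Han's signal is $\sqrt n$ times ours. See [Sha26] for recent applications.

This result belongs to a theory [ALMT14, TAH18, OT18] whose central estimate is Gordon's inequality [Gor88]. If $T$ lies in the unit sphere and has Gaussian width $w(T)$, and $G$ is a standard Gaussian $m\times n$ matrix, then
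$$\mathbb E\,s_{\min}(T)\ge\sqrt m-w(T)-1,\qquad s_{\min}(T):=\inf_{t\in T}\|Gt\|. \tag{1.3}$$
For convex problems, duality supplies a matching upper bound. Without convexity (1.3) can be far from an equality. For the normalized discrete cube with $m=n$, its right side is about $0.202\sqrt m$, while its left side is asymptotically at least $0.32\sqrt m$ [Sto13].

Many basic constraints are not convex: sparsity, low rank, a finite alphabet, or the range of a generative model. For separable problems, the replica method predicts that the LSE is in general governed by replica symmetry breaking [NOOK16, BMS19]. Rigorous results include one-sided bounds [Sto13] and moment computations at sublinear sparsity [GZ22]. Exact formulas are known for Bayes-optimal estimation, where the symmetry is not broken [BKM+19]. Stojnic [Sto23] has proposed multi-level formulas for bilinear min-max problems, in a framework that postulates the required concentration and stationarity properties.

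We know of no earlier formula valid for general sets. This paper gives one.

### 1.2. Risk asymptotics

Let $B$ be a standard Brownian motion in $\mathbb R^n$, and let $\gamma:[0,1]\to[0,\infty)$ be bounded and nondecreasing. Write $\bar\gamma(s)=\int_0^s\gamma$. Define the *penalized width* of a bounded set $T$ by
$$W_\gamma(T)=\sup_u\ \mathbb E\sup_{t\in T}\Big[\langle t,B_1\rangle-\frac12\int_0^1\gamma(s)\|t-u_s\|^2ds\Big], \tag{1.4}$$
where $u$ ranges over bounded progressively measurable processes. The point $t$ is chosen after seeing $B$, and pays for its distance from a running prediction $u$. Define also
$$D_m(\rho,\gamma)=\frac12\inf_{\lambda>0}\Big[\lambda\rho^2+m\int_0^1\frac{ds}{\lambda+\bar\gamma(s)}\Big]. \tag{1.5}$$

With $\rho(T)=\inf_{t\in T}\|t\|$, Theorem 2.1 states that, for every subset $T$ of the unit ball,
$$\mathbb E\,s_{\min}(T)=\sup_{T=T_1\cup\dots\cup T_m}\ \min_i\ \sup_\gamma\ \big[D_m(\rho(T_i),\gamma)-W_\gamma(T_i)\big]_++o(\sqrt m). \tag{1.6}$$
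The choice $\gamma=0$ gives Gordon's bound, and constant $\gamma$ gives the lifted bound of [Sto13]. Covers appear because different parts of $T$ may need different functions $\gamma$.

The right side of (1.6) is a quantity of the Gaussian sequence model. Indeed, the inner maximizer in (1.4) is the point of $T$ nearest to the observation $(B_1+\int\gamma u)/\bar\gamma(1)$.

Applying (1.6) to the shells of $K$ around $\mu_0$ gives the limiting residual of the LSE. It also gives a necessary and sufficient condition for the risk of all near minimizers to have a deterministic limit, and identifies that limit (Theorem 2.2).

The error terms are additive and come without a rate. Our results therefore describe risks of constant order. They do not give the relative asymptotics for vanishing risks that [Han23] obtains in the convex case.

### 1.3. Examples

For permutation invariant constraints, the covers can be eliminated and (1.4) becomes a one-dimensional control problem. Section 3 does this for best subset selection and for finite alphabets. The discrete cube yields the ground state energy of the negative Hopfield model.

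### 1.4. Proof techniques

Formula (1.6) is modeled on the Parisi formula, and its lower bound on $s_{\min}$ is the analogue of Guerra's bound [Gue03]. Proofs of the opposite bound for spin glasses [Tal06, ASS03, Pan13, HS23] use the structure of the cube or the sphere. An arbitrary set has no coordinate that can be removed, so we work only with the rows of $G$ and exchange them gradually for a Brownian field.

We use the control representation of [AC15, JT16] and the martingale viewpoint of [EMS21, Mou23]. Exchanging disorder for an external field follows the Hamilton–Jacobi approach of [Mou21]. The conditional central limit argument in Lemma 4.4 goes back to [DF84].

Two further ideas replace product structure.

- Conditionally on the selected point $t$, the optimally controlled field is strongly log-concave. Its macroscopic behavior is therefore a function of $t$, and can be fixed by partitioning $T$.
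- New rows can be added without changing that macroscopic behavior. This controls the Parisi functional at all values of its parameter simultaneously.

### 1.5. Organization and notation

Section 2 states the general results and Section 3 the examples. Section 4 develops the tools. Sections 5 and 6 prove Theorem 2.1, and Section 7 contains the remaining proofs.

We write $\|\cdot\|$ for the Euclidean norm and $\mathrm{KL}$ for relative entropy. Integrals without limits are over $[0,1]$. The letter $\gamma$ always denotes a bounded, nonnegative, nondecreasing function on $[0,1]$. Members of a cover of a set are nonempty subsets of it. Constants $C$ may change from line to line and never depend on $m$, $n$ or $T$.

## 2. Theory

### 2.1. The restricted minimum singular value

For a nonempty bounded set $T$, put
$$\mathsf p(T)=\sup_\gamma\big[D_m(\rho(T),\gamma)-W_\gamma(T)\big]_+,\qquad \mathsf p^*(T)=\sup_{T=T_1\cup\dots\cup T_m}\ \min_i\mathsf p(T_i).$$

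**Theorem 2.1.** There is a numerical sequence $\varepsilon_m\to0$ such that the following hold for all $m,n$ and every nonempty subset $T$ of the unit ball of $\mathbb R^n$.

1. $\mathbb E\,s_{\min}(T)\ge\mathsf p(T)-\varepsilon_m\sqrt m$.
2. $T$ has a cover by at most $m$ sets, each satisfying $\mathsf p(T_i)\ge\mathbb E\,s_{\min}(T)-\varepsilon_m\sqrt m$.
3. $|\mathbb E\,s_{\min}(T)-\mathsf p^*(T)|\le\varepsilon_m\sqrt m$.

Since $s_{\min}(T)$ is a 1-Lipschitz function of $G$, it has sub-Gaussian fluctuations of order one around its mean.

### 2.2. The constrained LSE

Consider a sequence of problems (1.1) with $m\to\infty$ and a fixed noise law. The dimension $n$ is arbitrary, and $\mu_0$ need not lie in $K$. For $J\subset[0,\infty)$, let
$$K_J=\{\mu\in K:\|\mu-\mu_0\|\in J\},\qquad \Psi_m(J)=m^{-1/2}\,\mathsf p^*\big(\{(\mu-\mu_0,\sigma):\mu\in K_J\}\big),$$
with $\Psi_m(J)=\infty$ if $K_J$ is empty. Call $\hat\mu\in K$ a *near minimizer* if $\|Y-X\hat\mu\|\le\inf_K\|Y-X\mu\|+o_P(\sqrt m)$.

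**Theorem 2.2.** Suppose that $\sup_{\mu\in K}\|\mu-\mu_0\|=O(1)$.

1. For all deterministic sets $J=J_m$ with $K_J\ne\emptyset$,
$$m^{-1/2}\inf_{\mu\in K_J}\|Y-X\mu\|=\Psi_m(J)+o_P(1).$$
2. Let $r_m$ be deterministic. Every sequence of near minimizers satisfies $\|\hat\mu-\mu_0\|=r_m+o_P(1)$ if and only if, for every $\eta>0$,
$$\liminf_m\big[\Psi_m(\{r:|r-r_m|\ge\eta\})-\Psi_m([0,\infty))\big]>0 .$$

To see the link with (1.2), keep only $\gamma=0$. One is then led to minimize $\sqrt{m(\sigma^2+r^2)}-w(K_{[0,r]})$ over $r$. For convex $K$, the stationarity condition corresponds to (1.2) through Chatterjee's description of the projection error [Cha14].

### 2.3. Basic properties

**Lemma 2.3.** Let $T$ lie in the unit ball.

1. The functional $\mathsf p$ is positively homogeneous and decreases under inclusion. We have $(w(T)-\|\gamma\|_\infty/2)_+\le W_\gamma(T)\le w(T)$. The map $\rho\mapsto D_m(\rho,\gamma)$ is nondecreasing and $\sqrt m$-Lipschitz, and vanishes at $0$. For $\rho\le1$, both $W_\gamma(T)$ and $D_m(\rho,\gamma)$ are 2-Lipschitz in $\gamma\in L^1$.
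2. For every $\eta>0$ there is $\Gamma=\Gamma(\eta)$ such that imposing $\gamma\le\Gamma\sqrt m$ lowers $\mathsf p(T)$ by at most $\eta\sqrt m$.
3. In any filtration for which $B$ is a Brownian motion, and for any bounded progressively measurable $u$, the supremum $S$ over $t$ in (1.4) satisfies $\mathbb Ee^{\lambda(S-W_\gamma(T))}\le e^{\lambda^2/2}$ for all $\lambda>0$. In particular, enlarging the filtration does not change $W_\gamma(T)$.

## 3. Examples

### 3.1. Best subset selection and finite alphabets

Let $m/n\to\alpha\in(0,\infty)$. Let the coordinates of $\sqrt n\mu_0$ be i.i.d. with a law $P_0$ of finite variance, independent of $(X,\xi)$. We consider two constraints. Each comes with a class $\mathcal V$ of laws $\nu$ of square integrable pairs $(U,Z)$ with $U\sim P_0$.

- *Best subset selection.* Here $K=\{\mu:\|\mu\|_0\le\kappa n\}$ with $0<\kappa<\alpha$, and $\mathcal V$ is defined by $\mathbb P(Z\ne0)\le\kappa$.
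- *A finite alphabet $\mathsf A\subset\mathbb R$.* Here $K=n^{-1/2}\mathsf A^n$, and $\mathcal V$ is defined by $Z\in\mathsf A$.

For $\nu\in\mathcal V$, put $r(\nu)^2=\mathbb E(Z-U)^2$ and
$$w_\gamma(\nu)=\sup\ \mathbb E\Big[ZB_1-\frac12\int\gamma(s)(Z-u_s)^2ds\Big].$$
The supremum is over filtered probability spaces carrying a real Brownian motion $B$, a progressively measurable $u$, and a pair $(U,Z)\sim\nu$ with $U$ measurable at time $0$. Let $D_\alpha$ be (1.5) with $\alpha$ in place of $m$, and set
$$\Psi(r)=\inf_{\nu\in\mathcal V:\ r(\nu)\le r}\ \sup_\gamma\Big[D_\alpha\big(\sqrt{\sigma^2+r^2},\gamma\big)-w_\gamma(\nu)\Big]_+,\qquad\Psi_*=\inf_{r\ge0}\Psi(r).$$

**Theorem 3.1.** For either constraint, $n^{-1/2}\min_K\|Y-X\mu\|\to\Psi_*$ in probability. For every sequence of near minimizers and every $\eta>0$,
$$\mathbb P\Big(\operatorname{dist}\big(\|\hat\mu-\mu_0\|,\{r:\Psi(r)\le\Psi_*+\eta\}\big)\le\eta\Big)\to1 .$$
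In particular, if all minimizing sequences of $\Psi$ converge to the same $r_*$, then $\|\hat\mu-\mu_0\|^2\to r_*^2$ in probability.

### 3.2. Euclidean discrepancy

Let $\Phi_\gamma$ solve $\partial_s\Phi+\frac12(\partial_h^2\Phi+\gamma(s)(\partial_h\Phi)^2)=0$ on $[0,1]\times\mathbb R$, with $\Phi(1,h)=|h|$.

**Corollary 3.2.** If $m/n\to\alpha$, then in probability
$$\frac1n\min_{z\in\{\pm1\}^n}\|Gz\|\to\sup_\gamma\Big[D_\alpha(1,\gamma)-\Phi_\gamma(0,0)+\frac12\int\gamma\Big]_+ .$$

For $\alpha=1$, the choices $\gamma\equiv0$ and $\gamma\equiv2.7$ give the values $0.202$ and $0.320$ quoted in the introduction.

## 4. The controlled sequence model

### 4.1. The value function

Fix a finite set $T\subset\mathbb R^n$ and weights $\varphi:T\to\mathbb R$. Fix bounded measurable $a,x:[0,1]\to[0,\infty)$ with $\inf a>0$. Let $\Phi$ solve
$$\partial_y\Phi+\frac{a^2}2\big(\Delta\Phi+x\|\nabla\Phi\|^2\big)=0,\qquad\Phi(1,h)=\log\sum_{t\in T}e^{\varphi(t)+\langle h,t\rangle}.$$
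Put $F=F(T,\varphi;a,x)=\Phi(0,0)$ and $p_h(t)=e^{\varphi(t)+\langle h,t\rangle-\Phi(1,h)}$.

We use the following standard facts. The solution is convex in $h$, its spatial derivatives of positive order are bounded, $\nabla\Phi\in\operatorname{conv}T$, and Itô's formula applies to it. They follow from the Cole–Hopf transformation for step functions $x$, and by approximation in general. The arguments in [AC15, JT16, EMS21] are written for $n=1$ and apply in each fixed dimension.

Let $(\mathcal F_y)$ be the filtration of $B$. A *strategy* is a bounded progressively measurable $u$, together with a point $t\in T$ drawn from a kernel $\mathsf k(\cdot|B)$. Its field and its score are
$$h_y=\int_0^ya\,dB+\int_0^yxa^2u,\qquad\varrho_y=2\langle t,u_y\rangle-\|u_y\|^2 .$$
Its *payoff* is
$$\Pi=\mathbb E\Big[\varphi(t)-\log\mathsf k(t|B)+\Big\langle t,\int a\,dB\Big\rangle+\frac12\int xa^2\varrho\Big]. \tag{4.1}$$
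With $\nabla\Phi$ evaluated along $h$, Itô's formula gives
$$\Phi(y,h_y)=F+\int_0^ya\langle\nabla\Phi,dB\rangle+\frac12\int_0^yxa^2\big(\|u\|^2-\|u-\nabla\Phi\|^2\big). \tag{4.2}$$
Hence
$$F-\Pi=\frac12\mathbb E\int xa^2\|u-\nabla\Phi\|^2+\mathbb E\,\mathrm{KL}\big(\mathsf k(\cdot|B)\,\|\,p_{h_1}\big). \tag{4.3}$$

Thus $F$ is the largest payoff. It is attained by the *optimal strategy* $u_y=\nabla\Phi(y,h_y)$, $\mathsf k=p_{h_1}$. Let $P$ be the resulting law of $(B,t)$. Under $P$ we have $du=a\nabla^2\Phi\,dB$ and $u_y=\mathbb E[t|\mathcal F_y]$.

From now on in this section, $T$ lies in the unit sphere. Put $q(y)=\mathbb E_P\|u_y\|^2$, so that $q'=a^2\mathbb E\|\nabla^2\Phi\|_F^2$. Differentiating the equation twice shows that $\Delta\Phi(y,h_y)$ has drift $-xa^2\|\nabla^2\Phi\|_F^2$. Its terminal value is $1-\|u_1\|^2$. Therefore, for bounded $f$,
$$\mathbb E_P\Big\langle t,\int f\,dB\Big\rangle=\int fa\chi,\qquad\chi(y)=1-q(1)+\int_y^1x\,dq. \tag{4.4}$$
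If $x(y)=\pi([0,y])$ for a probability measure $\pi$ on $[0,1]$, then integration by parts gives
$$\chi(y)+x(y)q(y)=1-\int_{(y,1]}q\,d\pi. \tag{4.5}$$

### 4.2. Changes of measure

Let $Q$ be a law of $(B,t)$ with $\mathrm{KL}(Q\|P)<\infty$. By Föllmer's theorem (see [Leh13]), there is an adapted $v$ such that $B-\int_0^\cdot v$ is a $Q$-Brownian motion. The relative entropy on $\mathcal F_y$ equals $\frac12\mathbb E_Q\int_0^y\|v\|^2$. Define the cost
$$\mathcal C_x(Q)=\mathbb E_Q\int\frac{\|v\|^2}{2x}+\mathbb E_Q\,\mathrm{KL}\big(Q(\cdot|B)\,\|\,p_{h_1}\big).$$
In the next two lemmas, $u$ is the optimal process, viewed as a function of $B$.

**Lemma 4.1.** Let $(\tilde a,\tilde x)$ be another pair of parameters with $\inf\tilde x>0$. Let $\psi:T\to\mathbb R$, and suppose that $Q(t\in A)=1$. Then
$$F(A,\varphi+\psi;\tilde a,\tilde x)-F\ \ge\ \mathbb E_Q\Big[\psi(t)+\Big\langle t,\int(\tilde a-a)dB\Big\rangle-\int(\tilde a-a)\langle u,dB\rangle+\frac12\int(\tilde x\tilde a^2-xa^2)\varrho\Big]-\mathcal C_{\tilde x}(Q).$$
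If $A=T$ and $(\tilde a,\tilde x)=(a,x)$, equality holds for some $Q$.

*Proof.* Let $\tilde\Phi$ be the solution for the new problem. Let $\tilde h$ be the field built from $(\tilde a,\tilde x)$ and a process $\tilde u$. Take the $Q$-expectation in (4.2), complete the square, and use the Gibbs variational principle at time 1. This gives
$$\tilde\Phi(0,0)\ge\mathbb E_Q\Big[(\varphi+\psi)(t)-\log Q(t|B)+\langle t,\tilde h_1\rangle-\int\frac{\|\tilde x\tilde a\tilde u+v\|^2}{2\tilde x}\Big]. \tag{4.6}$$
Equality holds when $v=\tilde x\tilde a(\nabla\tilde\Phi-\tilde u)$ and $t$ is drawn from the new Gibbs law.

Now take $\tilde u=u$, and substitute
$$\varphi(t)=\log p_{h_1}(t)-\langle t,h_1\rangle+F+\int a\langle u,dB\rangle+\frac12\int xa^2\|u\|^2 .$$
Since $\mathbb E_Q\int\tilde a\langle u,v\rangle=\mathbb E_Q\int\tilde a\langle u,dB\rangle$, the claim follows. ∎

**Lemma 4.2.** Suppose that $c\le x\le1$ and $cm\le a^2\le m/c$. For every progressively measurable $e$ with $\|e_y\|\le1$,
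$$\mathbb E_Q\Big|\int\langle e_y,t-u_y\rangle\,dy\Big|\le C_c\sqrt{\frac{\mathrm{KL}(Q\|P)+1}m}.$$

*Proof.* Apply (4.6) to the original problem. For $\tilde u=u$ its right side equals $F-\mathcal C_x(Q)$. Taking $\tilde u=u+z$ and subtracting gives
$$\mathbb E_Q\int\Big[xa^2\langle t-u,z\rangle-\frac12xa^2\|z\|^2-a\langle v,z\rangle\Big]\le\mathcal C_x(Q).$$
Bound $a\langle v,z\rangle$ by $xa^2\|z\|^2/2+\|v\|^2/(2x)$. Take $z=\theta me/(xa^2)$ and optimize over $\theta\in\mathbb R$. This gives $|\mathbb E_Q\int\langle e,t-u\rangle|\le C_c\sqrt{\mathrm{KL}(Q\|P)/m}$.

Apply this bound to $Q$ conditioned on each sign of the integral. The conditioning raises the relative entropy by at most $\log2$ on average. ∎

### 4.3. The selected point determines the field

For $y\in[0,1]$, put
$$V_y=m^{-1}\big(\langle t,h_y\rangle,\ \Phi(y,h_y)-F\big)\in\mathbb R^2,\qquad\bar V_y(t)=\mathbb E_P[V_y\mid t].$$

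**Lemma 4.3.** Suppose that $x(y)=\pi([0,y])$ for a probability measure $\pi$, and that $a^2\le m/c$. Every strategy with $F-\Pi\le\kappa m$ satisfies
$$\mathbb E\|V_y-\bar V_y(t)\|\le C_c\sqrt{\kappa+1/m},$$
where $V_y$ is computed from the field of that strategy.

*Proof.* By Girsanov's theorem and (4.2), the optimal field has density $\exp\int x\,d\Phi(y,h_y)$ relative to the law of $\int_0^\cdot a\,dB$. Integrating by parts, the joint density of $(h,t)$ under $P$ is
$$\exp\Big(\varphi(t)+\langle h_1,t\rangle-\int\Phi(y,h_y)\,\pi(dy)\Big).$$
For fixed $t$ this is a log-concave function of the path $h$. By Prékopa's theorem and finite-dimensional approximation, the law of $h_y$ given $t$ has a log-concave density relative to $\mathcal N(0,\int_0^ya^2\cdot I_n)$. It therefore satisfies Gaussian concentration [Led01].

Both coordinates of $mV_y$ are 1-Lipschitz in $h_y$. So, under $P$, both coordinates of $V_y-\bar V_y(t)$ are sub-Gaussian with variance proxy $1/(cm)$.

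Since $x\le1$, Girsanov's theorem and (4.3) show that the law of $(h,t)$ under the given strategy has relative entropy at most $\kappa m$ with respect to its law under $P$. The entropy inequality concludes the proof. ∎

### 4.4. The cost of one measurement

On a probability space with law $P$, let $\mathcal G_0\subset\dots\subset\mathcal G_{J+1}$ be $\sigma$-fields, with $\mathcal G_0$ trivial and $\mathcal G_{J+1}$ the full $\sigma$-field. Let $0<\zeta_0\le\dots\le\zeta_J\le1$. For a random variable $S$ with values in $[-\infty,0]$, define
$$S_{J+1}=S,\qquad S_j=\zeta_j^{-1}\log\mathbb E\big[e^{\zeta_jS_{j+1}}\,\big|\,\mathcal G_j\big],\qquad\mathcal N_P(S)=S_0 .$$
When $S_0$ is finite, let $Q_S$ have density $\prod_je^{\zeta_j(S_{j+1}-S_j)}$. Write $\mathrm{KL}_j$ for the entropy of $Q$ relative to $P$ on $\mathcal G_j$. The Gibbs variational principle, the definition, and Jensen's inequality give, respectively,
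$$\mathcal N_P(S)=\max_Q\Big[\mathbb E_QS-\sum_{j=0}^J\frac{\mathrm{KL}_{j+1}-\mathrm{KL}_j}{\zeta_j}\Big],\quad\text{attained at }Q_S, \tag{4.7}$$
$$\mathcal N_P(S+S')=\mathcal N_P(S)+\mathcal N_{Q_S}(S'),\qquad\mathcal N_P(S)\ge\zeta_0^{-1}\log\mathbb Ee^{\zeta_0S}\ge\mathbb ES. \tag{4.8}$$

Fix $\beta\ge1$. For a probability measure $\nu$ on $[0,1]$, put
$$d_\nu(y)=\frac1\beta+\int_y^1\nu([0,z])\,dz,\qquad H(\nu)=-\frac12\int\frac{dy}{d_\nu(y)} .$$

**Lemma 4.4.** Given $\beta$, $J$ and $\varepsilon>0$, there is $\theta>0$ with the following property. Suppose that $\zeta_0\ge\varepsilon$. Let $t$ be a random unit vector, and let $0=q_0\le q_1\le\dots\le q_{J+1}=1$. Suppose that for $1\le j\le J$ there are $\mathcal G_j$-measurable vectors $u_j$ in the unit ball such that
$$\mathbb E\big|\|u_j\|^2-q_j\big|\le\theta,\qquad\mathbb E|\langle e,t-u_j\rangle|\le\theta \tag{4.9}$$
for every $\mathcal G_j$-measurable $e$ in the unit ball. Let $\nu$ have distribution function $\zeta_j$ on $[q_j,q_{j+1})$. Then, for an independent standard Gaussian vector $g$,
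$$\Big|\mathbb E_g\,\mathcal N_P\Big(-\frac\beta2\langle g,t\rangle^2\Big)-H(\nu)\Big|\le\beta^2\zeta_0 .$$

*Proof.* Consider any sequence of instances with $\theta\to0$. Put $M_j=\mathbb E[t|\mathcal G_j]$. By (4.9), both $\|M_j\|^2-q_j$ and $\|\operatorname{Cov}(t|\mathcal G_j)\|_{\rm op}$ tend to $0$ in $L^1$ for $1\le j\le J$.

Fix such a $j$. Let $z=M_{j+1}-M_j$, let $z'$ be a conditionally independent copy given $\mathcal G_j$, and put $s=q_{j+1}-q_j$. Then $\|z\|^2-s\to0$ and $\langle z,z'\rangle\to0$ in $L^1$. For each $\lambda\in\mathbb R$ it follows that
$$\mathbb E\Big|\mathbb E\big[e^{i\lambda\langle g,z\rangle}\big|\mathcal G_j,g\big]-e^{-\lambda^2s/2}\Big|^2=\mathbb E\Big[e^{-\lambda^2\|z-z'\|^2/2}-2e^{-\lambda^2(\|z\|^2+s)/2}+e^{-\lambda^2s}\Big]\to0. \tag{4.10}$$

Define
$$f_j(\omega)=-\frac12\int_{q_j}^1\frac{dy}{d_\nu(y)}-\frac{\omega^2}{2d_\nu(q_j)}.$$
For a standard normal $N$, a Gaussian integral gives $e^{\zeta_jf_j(\omega)}=\mathbb Ee^{\zeta_jf_{j+1}(\omega+\sqrt sN)}$.

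We claim that $S_j-f_j(\langle g,M_j\rangle)\to0$ in probability for $j\ge1$. For $j=J+1$ the two sides are equal. Assume the claim for $j+1$. Both of its terms are nonpositive, so we may replace $S_{j+1}$ by $f_{j+1}(\langle g,M_{j+1}\rangle)$ in the formula for $e^{\zeta_jS_j}$, with an error tending to $0$ in $L^1$. The function $e^{\zeta_jf_{j+1}}$ is a multiple of the Fourier transform of a Gaussian law with variance at most $\beta$. Hence (4.10) gives $e^{\zeta_jS_j}-e^{\zeta_jf_j(\langle g,M_j\rangle)}\to0$ in $L^1$. Since $\langle g,M_j\rangle$ is tight, the claim follows for $j$.

By (4.8), $0\ge S_1\ge-\frac\beta2\mathbb E[\langle g,t\rangle^2|\mathcal G_1,g]$, so $S_1$ is bounded in $L^2$. Jensen's inequality gives
$$\mathbb ES_1\le\mathbb E_gS_0\le\zeta_0^{-1}\log\mathbb Ee^{\zeta_0S_1}.$$
Up to $o(1)$, the right side is $f_0(0)=H(\nu)$ and the left side is $\mathbb Ef_1(\sqrt{q_1}N)$. These two numbers differ by at most $\beta^2\zeta_0/4$. ∎

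## 5. The free energy of a finite set

### 5.1. Setting and outline

Throughout this section $\beta\ge1$ is fixed and $T$ is a finite subset of the unit sphere. Let $g_i$ be the rows of $G$, and put
$$\varphi_k(t)=-\frac\beta2\sum_{i\le k}\langle g_i,t\rangle^2,\qquad\mathcal Z_k=\sum_{t\in T}e^{\varphi_k(t)} .$$
Call a Lipschitz function $b:[0,1]\to(0,\infty)$ *admissible* if $x_b=b'/b^2$ has a nondecreasing version with values in $[0,1]$. For $A\subset T$ and $\tau\in(0,1]$, define the Parisi functional
$$\mathsf P_\tau(A,\varphi;b)=\frac1mF\big(A,\varphi;\sqrt{\tau m}\,b,x_b\big)+\tau L(b),\qquad L(b)=\frac1{2\beta}\int b^2-\frac12\int b-\frac{b(1)}2 .$$
Here $\tau m$ is the number of rows that the field stands for. With these parameters $xa^2=\tau mb'$, so the payoff of a fixed strategy is affine in $b$.

We first show that exchanging field for rows cannot increase this functional, for any fixed $b$. We then show that the exchange cannot decrease it, once it is optimized over $b$ and over covers.

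### 5.2. The upper bound

**Proposition 5.1.** Fix $M\ge1$. Uniformly over $T$ and over admissible $b$ with $1/M\le b\le M$,
$$m^{-1}\mathbb E\log\mathcal Z_m\le\mathsf P_1(T,0;b)+o(1).$$

*Proof.* Fix $\varepsilon\in(0,1/2)$. Constants $C$ depend only on $\beta$ and $M$.

Choose a nondecreasing $(C/\varepsilon)$-Lipschitz function $x$ with $x(0)=\varepsilon$, $x(1)=1$ and $\|x-x_b\|_{L^1}\le C\varepsilon$. Let $\pi$ have distribution function $x$. Choose $J$ so that $x$ varies by at most $\varepsilon$ on intervals of length $2/J$, and take $\theta$ from Lemma 4.4.

Divide each window $[(j-1)/J,j/J]$ into intervals $I$ of a small length $r$. Put $\tilde x=x-\sum_I\omega_I\mathbf 1_I$, where the $\omega_I$ are independent and uniform on $[0,\varepsilon/2]$. Let $a_k=\sqrt{m-k}\,b$.

Fix $k<k_1:=\lfloor(1-\varepsilon)m\rfloor$ and condition on $g_1,\dots,g_k$. Let $P$, $u$, $q$ refer to the optimal strategy for $(T,\varphi_k;a_{k+1},\tilde x)$.

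**(Step 1: concentration.)** Let $R_I=\int_Ia_{k+1}^2\varrho$. Apply Lemma 4.1 with the exponents $\tilde x\pm m^{-1/2}\mathbf 1_I$, taking for $Q$ the law $P$ conditioned on $R_I$ being above, respectively below, its median. Adding the two bounds gives
$$m^{-1/2}\,\mathbb E_P|R_I-\mathbb E_PR_I|\le C\big[F(\tilde x+m^{-1/2}\mathbf 1_I)+F(\tilde x-m^{-1/2}\mathbf 1_I)-2F(\tilde x)\big]+C/\varepsilon .$$
By (4.1), $F$ is $Cm$-Lipschitz in $\omega_I$. So the average of the bracket over $\omega_I$ is at most $C/\varepsilon$. With $\omega$-probability $1-o(1)$, we thus have $\mathbb E_P|R_I-\mathbb E_PR_I|=o(m)$ for all $I$.

In window $j$, choose an interval $[y_j,y_j+r]$ on which $q$ increases by at most $Jr$. On this interval $\mathbb E\|u_y-u_{y_j}\|\le\sqrt{Jr}$. Lemma 4.2 then gives
$$\mathbb E|\langle e,t-u_{y_j}\rangle|\le\sqrt{Jr}+o(1)$$
for every $\mathcal F_{y_j}$-measurable $e$ in the unit ball. Consequently, on this interval, $\varrho_y$ is within $C\sqrt{Jr}+o(1)$ of $\|u_{y_j}\|^2$ in $L^1$. The concentration of $R_I$ therefore passes to $\|u_{y_j}\|^2$. If $r$ is small enough, (4.9) holds for large $m$ with $\mathcal G_j=\mathcal F_{y_j}$ and $q_j=q(y_j)$.

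**(Step 2: adding a row.)** Take $\zeta_j=x(1\wedge\frac{j+1}J)$. This dominates $\tilde x$ on $[y_j,y_{j+1})$, where $y_0=0$ and $y_{J+1}=1$. The measure $\nu$ of Lemma 4.4 is within $2\varepsilon$ of the image measure $q_\#\pi$ in Kolmogorov distance. The equality case of Lemma 4.1, (4.7) and Lemma 4.4 give
$$\mathbb E_{g_{k+1}}F(T,\varphi_{k+1};a_{k+1},\tilde x)-F(T,\varphi_k;a_{k+1},\tilde x)\le H(q_\#\pi)+C\varepsilon . \tag{5.1}$$
For the exceptional values of $\omega$, the left side is nonpositive while $H\ge-\beta/2$. They therefore contribute only $o(1)$ on average.

**(Step 3: removing field.)** Evaluate the same strategy with volatility $a_k$. By (4.1), (4.4) and (4.5),
$$F(T,\varphi_k;a_k,\tilde x)-F(T,\varphi_k;a_{k+1},\tilde x)\ge\frac12\int b^2\Big(1-\int_{(y,1]}q\,d\pi\Big)dy-C\varepsilon-o(1). \tag{5.2}$$
On the other hand,
$$d_{q_\#\pi}(y)=\frac1\beta+1-\int\max(y,q)\,d\pi\le\frac1\beta+1-yx(y)-\int_{(y,1]}q\,d\pi .$$
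Using $-1/d\le-2b+b^2d$, we see that the right side of (5.1) minus the right side of (5.2) is at most
$$-\int b+\frac1{2\beta}\int b^2-\frac12\int yxb^2+C\varepsilon+o(1)\le L(b)+C\varepsilon+o(1).$$

Take expectations and sum over $k<k_1$. The strategy $u=0$, $\mathsf k=p_0$ shows that $F(T,\varphi_{k_1};a_{k_1},\tilde x)\ge\log\mathcal Z_{k_1}\ge\log\mathcal Z_m$. Replacing $\tilde x$ by $x_b$ in $F(T,0;a_0,\tilde x)$ costs at most $C\varepsilon m$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

### 5.3. The lower bound

Fix $\varepsilon\in(0,1/2)$. Let $\mathcal B$ be the set of admissible $b$ with $b(1)=\beta$ and $x_b\ge\varepsilon$. Equivalently, $b=1/d_\pi$ for a probability measure $\pi$ on $[0,1]$ with $\pi(\{0\})\ge\varepsilon$. Thus $1/2\le b\le\beta$, and $\mathcal B$ is compact in $W^{1,1}$.

The set $\mathcal B$ is also convex. Concavity of $1/b$ is preserved because a weighted harmonic mean of positive concave functions is concave. The other conditions are $b'\ge\varepsilon b^2$, $b(1)=\beta$ and $b'(1-)\le\beta^2$, all of which are convex.

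Define
$$\mathcal P_\tau(T,\varphi)=\min_{\text{covers}}\ \max_i\ \min_{b\in\mathcal B}\mathsf P_\tau(T_i,\varphi;b),$$
where the covers $(T_i)$ of $T$ have at most $\sqrt m$ members.

**Lemma 5.2.** Fix $M\ge1$. There is $j_0$ such that the following holds whenever $m\ge j_0$, $\tau\in[\varepsilon,1]$, $\log|T|\le Mm$ and $\|\varphi\|_\infty\le Mm$. For some integer $k\in[m/j_0,\varepsilon m/2]$,
$$\mathbb E\,\mathcal P_{\tau-k/m}(T,\varphi+\varphi_k)\ge\mathcal P_\tau(T,\varphi)-C_\beta\,\varepsilon k/m .$$
The constant $C_\beta$ depends only on $\beta$.

*Proof.* If the lemma fails, there is a counterexample for each $j_0$. So it suffices to take any sequence of instances with $m\to\infty$, and to find a subsequence and a fixed $\delta\in(0,\varepsilon/2)$ for which $k=\lfloor\delta m\rfloor$ eventually works. We pass to subsequences freely. In particular $\tau$ converges, and we use the same letter for its limit.

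Write $I(f)=m^{-1/2}\langle t,\int f\,dB\rangle$. Since $\log|T|\le Mm$, every strategy satisfies
$$\mathbb E|I(f)|\le C\|f\|_{L^2}. \tag{5.3}$$
By (4.1), the functions $\mathsf P_\tau(A,\varphi;\cdot)$, for nonempty $A\subset T$, are therefore uniformly bounded and uniformly Lipschitz on $\mathcal B$. They increase with $A$.

**(Step 1: an indecomposable piece.)** Call $A$ *$\eta$-indecomposable* if every cover of $A$ by at most $1/\eta$ sets has a member $A'$ with
$$\mathsf P_\tau(A',\varphi;\cdot)\ge\mathsf P_\tau(A,\varphi;\cdot)-\eta\quad\text{on all of }\mathcal B .$$
If $A$ fails this property, split it using a cover that witnesses the failure. For each member, the sum of the functional over a fixed, sufficiently fine finite net of $\mathcal B$ drops by at least $\eta/2$. This sum is bounded, so repeated splitting ends after a bounded number of generations.

Hence $T$ has a cover by $\eta$-indecomposable sets whose number is bounded independently of $m$. Let $\eta=\eta_m\to0$ so slowly that this number is at most $\sqrt m$. One member $A$ then satisfies $\min_{\mathcal B}\mathsf P_\tau(A,\varphi;\cdot)\ge\mathcal P_\tau(T,\varphi)$.

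Along a subsequence, $\mathsf P_\tau(A,\varphi;\cdot)$ converges uniformly to a function $\mathsf P_\infty$. Let $b=1/d_\pi$ minimize $\mathsf P_\infty$, and put $x=x_b$. Then
$$\mathsf P_\infty(b)\ge\limsup\mathcal P_\tau(T,\varphi). \tag{5.4}$$

**(Step 2: a deterministic profile.)** Let $\bar V_y(t)$ be as in Lemma 4.3, for the problem $(A,\varphi;\sqrt{\tau m}\,b,x)$. Partition $A$ by the values of $\arctan\bar V_y(t)$, taken coordinatewise, at the first $i_m$ rationals $y\in[0,1]$ and to accuracy $1/i_m$. If $i_m\to\infty$ slowly, there are at most $1/\eta_m$ classes.

So some class $A'$ also satisfies $\mathsf P_\tau(A',\varphi;\cdot)\to\mathsf P_\infty$ uniformly. Along a subsequence, for every rational $y$, the function $\bar V_y$ converges uniformly on $A'$ to a constant in $[-\infty,\infty]^2$.

For $c\in\mathcal B$, let $\mathsf S_c$ be the optimal strategy for $A'$ with parameter $c$. In the problem for $A$ with parameter $b$, it satisfies $F-\Pi\le\kappa m$, where $\kappa=C\|c-b\|_{W^{1,1}}+o(1)$. By (4.2) and (4.3), up to an $L^1$ error $C\kappa+o(1)$,
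$$V_y=\Big(\sqrt\tau\,I(b\mathbf 1_{[0,y]})+\tau\int_0^yb'\langle t,u\rangle,\ \ \frac\tau2\int_0^yb'\|u\|^2\Big).$$
Lemma 4.2, applied to the problem for which $\mathsf S_c$ is optimal, gives $\int f\langle t-u,u\rangle\to0$ in $L^1$ for bounded $f$.

Now apply Lemma 4.3. Taking $c=b$ first shows that the limits of $\bar V_y$ are finite. It follows that, under $\mathsf S_c$, the variables
$$I(b\mathbf 1_{[0,y]}),\qquad\int_0^yb'\|u\|^2,\qquad\int_0^yb'\varrho$$
are within $C\sqrt\kappa+o(1)$, in $L^1$, of constants that do not depend on $c$.

From now on $P$ is the law of $\mathsf S_b$. By Helly's theorem, we may assume that $\mathbb E_P\|u_y\|^2\to q(y)$ for every $y$, with $q$ nondecreasing. Define $\chi$ by (4.5). Approximate $f/b$ and $f/b'$ by step functions, and use (5.3) and (4.4). For every bounded $f$ we obtain, in $L^1(P)$,
$$I(f)\to\sqrt\tau\int fb\chi,\qquad\int f\varrho\to\int fq,\qquad\int f\|u\|^2\to\int fq. \tag{5.5}$$
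For each fixed $f$, the same limits hold under $\mathsf S_c$ up to an error that vanishes as $c\to b$.

**(Step 3: first-order conditions.)** For $c\in\mathcal B$ and $s\in[\varepsilon/2,1]$, put
$$\Lambda(s,c)=\mathsf P_\infty(b)+\sqrt\tau\int(\sqrt s\,c-\sqrt\tau\,b)\,b\chi+\frac12\int(sc'-\tau b')q+sL(c)-\tau L(b).$$
Let $b_\lambda=b+\lambda(c-b)$. The payoff of $\mathsf S_{b_\lambda}$ is affine in the parameter, and at $b$ it is at most the optimal payoff. Step 2 therefore gives
$$\mathsf P_\infty(b)\le\mathsf P_\infty(b_\lambda)\le\Lambda(\tau,b_\lambda)+o(\lambda),\qquad\lambda\downarrow0 .$$
Thus the derivative of $\Lambda(\tau,\cdot)$ at $b$ in the direction $c-b$ is nonnegative. Since this function is quadratic,
$$\Lambda(\tau,c)\ge\mathsf P_\infty(b)+\frac\tau{2\beta}\|c-b\|_{L^2}^2,\qquad c\in\mathcal B. \tag{5.6}$$

We next identify $q$ on the support of $\pi$. Put $p(y)=q(y)-y$ and $R(y)=\int_{(y,1]}p\,d\pi$. Then $\chi=1/b-1/\beta-xp-R$. If $f(1)=0$, the derivative of $\Lambda(\tau,\cdot)/\tau$ at $b$ in the direction $f$ is
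$$\int f\Big(b\chi+\frac b\beta-\frac12\Big)+\frac12\int f'q=-\int fb\,(xp+R)+\frac12\int f'p .$$
Moving $x$ towards $x_c$ corresponds to the direction $f(y)=-b(y)^2\int_y^1(x_c-x)$. Using $b'=xb^2$, we obtain
$$\int(x_c-x)\,\mathsf g\ge0\quad\text{for all }c\in\mathcal B,\qquad\text{where }\ \mathsf g(y)=\frac12b(y)^2p(y)+\int_0^yb^3R .$$
Hence $\pi-\varepsilon\delta_0$ is supported on the minimizers of $y\mapsto\int_y^1\mathsf g$. There are three cases.

- At an interior minimizer, $\mathsf g(y+)\le0\le\mathsf g(y-)$. Since $\mathsf g$ can only jump upwards, $q$ is continuous at $y$ and $\mathsf g(y)=0$.
- If $1$ is a minimizer, then $\mathsf g(1)\ge0$, while $p(1)\le0$.
- If $0$ is a minimizer, then $q(0+)=0$.

Consequently
$$0\ge\int_{(0,1]}\mathsf g\,p\,d\pi=\frac12\int_{(0,1]}b^2p^2\,d\pi+\int b^3R^2\,dy .$$
So $q(y)=y$ for $\pi$-almost every $y\in(0,1]$, and $R=0$. In particular $\chi+xq=1/b-1/\beta+xy$, and therefore
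$$\partial_s\Lambda(\tau,b)=\frac12\int b^2(\chi+xq)+L(b)=-\frac12\int b=H(\pi). \tag{5.7}$$

**(Step 4: adding rows while keeping the profile.)** Choose common continuity points $0<y_1<\dots<y_J<1$ of $x$ and $q$. Set
$$\mathcal G_j=\mathcal F_{y_j},\qquad q_j=q(y_j),\qquad\zeta_0=\varepsilon,\qquad\zeta_j=x(y_j).$$
By Step 3, the measure $\nu$ of Lemma 4.4 converges weakly to $\pi$ as the mesh tends to zero. Fix the points so that $|H(\nu)-H(\pi)|\le\varepsilon$, and take $\theta$ from Lemma 4.4.

For a small fixed $r>0$ and all large $m$, there is an event $E$ with $P(E)\ge1/2$ on which the following hold.

(a) Uniformly over $c\in\mathcal B$,
$$I(c)=\sqrt\tau\int cb\chi+o(1),\qquad\int c'\varrho=\int c'q+o(1),\qquad m^{-1/2}\int c\langle u,dB\rangle=o(1).$$

(b) For each $j$,
$$\frac1r\int_{y_j}^{y_j+r}\|u_y-u_{y_j}\|\,dy\le\frac\theta4,\qquad\big|\|u_{y_j}\|^2-q_j\big|\le\theta .$$

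For the first and third statements in (a), integrate by parts and use $0\le c'\le\beta^2$, together with (5.5) and Doob's inequality. The second follows from (5.5) and the compactness of $\{c':c\in\mathcal B\}$ in $L^1$. For (b), use $\mathbb E\|u_y-u_{y_j}\|^2\to q(y)-q_j$, the continuity of $q$ at $y_j$, Markov's inequality and (5.5).

Let $k=\lfloor\delta m\rfloor$. For $i\le k$, put
$$N_i=\mathcal N_P\big(\varphi_i(t)+\log\mathbf 1_E\big),$$
and let $Q_i$ be the optimizer in (4.7). It is supported on $E$. Using $P(\cdot|E)$ as a competitor in (4.7) gives
$$\mathrm{KL}(Q_i\|P)\le-N_i\le\frac\beta2\sum_{l\le k}\mathbb E_P\big[\langle g_l,t\rangle^2\,\big|\,E\big]+\frac{\log2}\varepsilon . \tag{5.8}$$
The summands are independent, with mean 1 and second moment at most 3. So the right side is at most $\beta k$ with probability $1-o(1)$.

Suppose that $-N_i\le\beta k$. By (b) and Lemma 4.2, every $\mathcal G_j$-measurable $e$ in the unit ball satisfies
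$$\mathbb E_{Q_i}|\langle e,t-u_{y_j}\rangle|\le\theta/4+C\sqrt\delta/r+o(1).$$
For small $\delta$, Lemma 4.4 thus applies to $Q_i$. By (4.8), the conditional mean of $N_{i+1}-N_i$ given $g_1,\dots,g_i$ is then at least $H(\pi)-2\beta^2\varepsilon$. In all cases it is at least $-\beta/2$.

Put $N=N_k-\varepsilon^{-1}\log m\le0$. Summing over $i$ and using (5.8), we get
$$\mathbb EN/m\ge\delta\big(H(\pi)-2\beta^2\varepsilon\big)-o(1),\qquad\mathbb E(N/m)^2\le\beta^2\delta^2+o(1). \tag{5.9}$$

**(Step 5: conclusion.)** Fix the rows, and take any cover of $T$ by at most $\sqrt m$ sets. The cover may depend on the rows. Some member $T_*$ has $Q_k(t\in T_*)\ge1/m$. By (4.8),
$$\mathcal N_P\big(\varphi_k(t)+\log\mathbf 1_{E\cap\{t\in T_*\}}\big)\ge N .$$
Let $Q$ be the optimizer for the left side. Lemma 4.1 and (a) give, simultaneously for all $c\in\mathcal B$,
$$\mathsf P_{\tau-k/m}(T_*,\varphi+\varphi_k;c)\ge\Lambda(\tau-\delta,c)+\frac{\mathbb E_Q\varphi_k-\mathcal C_{x_c}(Q)}m-o(1). \tag{5.10}$$

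Choose a neighborhood $\mathcal O$ of $b$ in $\mathcal B$, independent of $\delta$, on which two conditions hold. First, $x_c(y_j)\ge(1-\varepsilon)\zeta_j$ for every $j$. Second, $\partial_s\Lambda(s,c)\le H(\pi)+\varepsilon$ for $s$ near $\tau$. This is possible by the continuity of $x$ at the $y_j$ and by (5.7).

For $c\in\mathcal O$, the cost $\mathcal C_{x_c}(Q)$ is at most $(1-\varepsilon)^{-1}$ times the entropy term in (4.7). Since $\varphi_k\le0$, the right side of (5.10) is at least
$$\mathsf P_\infty(b)-\delta\big(H(\pi)+\varepsilon\big)+\frac N{(1-\varepsilon)m}-o(1).$$

For $c\notin\mathcal O$, the same comparison of costs holds with the factor $1/\varepsilon$. By (5.6) and compactness, there is $\Delta_0>0$ such that $\Lambda(\tau-\delta,c)\ge\mathsf P_\infty(b)+2\Delta_0$ outside $\mathcal O$ for all small $\delta$.

Combining the two cases, for small $\delta$ we have
$$\mathcal P_{\tau-k/m}(T,\varphi+\varphi_k)\ge\mathsf P_\infty(b)-\delta\big(H(\pi)+\varepsilon\big)+\frac N{(1-\varepsilon)m}-\Big(\frac{|N|}{\varepsilon m}-\Delta_0\Big)_+-o(1).$$
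By (5.9), the positive part has expectation at most $\beta^2\delta^2/(\varepsilon^2\Delta_0)+o(1)$. This is at most $\varepsilon\delta+o(1)$ when $\delta$ is small. Taking expectations and using (5.4), (5.9) and $|H(\pi)|\le\beta/2$ proves the lemma. ∎

**Proposition 5.3.** Fix $M_0$. Uniformly over $T$ with $\log|T|\le M_0m$,
$$m^{-1}\mathbb E\log\mathcal Z_m\ge\mathcal P_1(T,0)-C_\beta\,\varepsilon-o(1).$$

*Proof.* By a union bound, there is $M\ge M_0\vee1$ such that $\|\varphi_m\|_\infty\le Mm$ with probability $1-o(1)$.

Starting from $\tau=1$ and $\varphi=0$, apply Lemma 5.2 repeatedly. At each step use the smallest valid $k$ and the next $k$ rows of $G$. Stop when $\tau<\varepsilon$, or when the weights exceed $Mm$ in absolute value. There are at most $j_0$ steps. If $k_*$ rows have been used, then
$$\mathbb E\,\mathcal P_{1-k_*/m}(T,\varphi_{k_*})\ge\mathcal P_1(T,0)-C_\beta\varepsilon .$$

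Comparison with the equation for $x\equiv1$ gives $\mathcal P_\tau(T,\varphi_k)\le m^{-1}\log\mathcal Z_k+C_\beta\tau$. With probability $1-o(1)$ we have $k_*>(1-\varepsilon)m$, and hence $\mathcal Z_{k_*}\le\mathcal Z_{k_1}$ for $k_1=\lfloor(1-\varepsilon)m\rfloor$. The remaining event contributes $o(1)$, because $\max_k|\log\mathcal Z_k|/m$ is bounded in $L^2$. Finally, Jensen's inequality gives $\mathbb E\log\mathcal Z_{k_1}\le\mathbb E\log\mathcal Z_m+\beta(m-k_1)/2$. ∎

## 6. Proof of Theorem 2.1

### 6.1. Finite subsets of the sphere

**Lemma 6.1.** Let $A$ be a finite subset of the unit sphere, and let $b$ be admissible. Put $S=\int b^2$, and define $\gamma$ by $\gamma(S^{-1}\int_0^yb^2)=\sqrt{mS}\,x_b(y)$. Then
$$0\le\mathsf P_1(A,0;b)-\Big[\frac S{2\beta}-\sqrt{\frac Sm}\,\big(D_m(1,\gamma)-W_\gamma(A)\big)\Big]\le\frac{\log|A|}m .$$

*Proof.* In (4.1), the entropy term lies in $[0,\log|A|]$, and $\varrho=1-\|t-u\|^2$. After the time change $s=S^{-1}\int_0^yb^2$, the supremum of the other terms is
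$$\sqrt{mS}\,W_\gamma(A)+\frac m2\big(b(1)-b(0)\big).$$
Also $\bar\gamma(s)=\sqrt{m/S}\,(b(y)-b(0))$. The first-order condition in (1.5) is therefore solved by $\lambda=\sqrt{m/S}\,b(0)$. This gives $\sqrt{S/m}\,D_m(1,\gamma)=\frac12(b(0)+\int b)$. Substituting in the definition of $\mathsf P_1$ proves the claim. ∎

**Proposition 6.2.** Fix $M$. Statements (1) and (2) of Theorem 2.1 hold, with a uniform error $o(\sqrt m)$, for subsets $T$ of the unit sphere with $\log|T|\le Mm$. The cover in (2) has at most $\sqrt m$ members.

*Proof.* For every $\beta\ge1$,
$$-\frac\beta2s_{\min}(T)^2\le\log\mathcal Z_m\le-\frac\beta2s_{\min}(T)^2+Mm,\qquad\operatorname{Var}s_{\min}(T)\le1. \tag{6.1}$$

(1) Fix $\eta>0$. We may assume that $\mathsf p(T)>3\eta\sqrt m$. By Lemma 2.3(2), there is $\gamma\le\Gamma\sqrt m$ such that
$$\vartheta:=m^{-1/2}\big(D_m(1,\gamma)-W_\gamma(T)\big)\ge m^{-1/2}\mathsf p(T)-2\eta .$$
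Then $\eta\le\vartheta\le1$. The minimizer $\lambda$ in (1.5) solves $m\int(\lambda+\bar\gamma)^{-2}=1$, and lies in $[\sqrt m/(1+\Gamma),\sqrt m]$.

For $\beta\ge1\vee(\Gamma/\eta)$, define $b$ by
$$y(s)=m\int_0^s(\lambda+\bar\gamma)^{-2},\qquad b(y(s))=\frac{\beta\vartheta}{\sqrt m}\big(\lambda+\bar\gamma(s)\big).$$
This function is admissible, and is bounded above and below in terms of $\beta$ and $\eta$. In Lemma 6.1 it corresponds to $\gamma$ and to $S=\beta^2\vartheta^2$. Hence $\mathsf P_1(T,0;b)\le-\beta\vartheta^2/2+M$.

Proposition 5.1 and (6.1) give $\mathbb E\,s_{\min}(T)^2\ge m(\vartheta^2-2M/\beta-o(1))$. Let $m\to\infty$, then $\beta\to\infty$, and then $\eta\to0$.

(2) Minimizing over $S$ in Lemma 6.1 gives $\mathsf P_1(A,0;b)\ge-\beta\,\mathsf p(A)^2/(2m)$ for every admissible $b$. Let $(T_i)$ be a cover attaining $\mathcal P_1(T,0)$. Proposition 5.3 and (6.1) give
$$\mathbb E\,s_{\min}(T)^2\le\min_i\mathsf p(T_i)^2+m\big(2M/\beta+C_\beta\varepsilon+o(1)\big).$$
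Let $m\to\infty$, then $\varepsilon\to0$, and then $\beta\to\infty$. ∎

### 6.2. Arbitrary sets

Fix $\eta>0$. Take $\Gamma$ from Lemma 2.3(2), and put $R=\Gamma+2$. We prove (1) and (2) with error $C\eta\sqrt m$ for large $m$, where $C$ is absolute.

Statement (3) then follows from Gaussian concentration. Indeed, for every cover by $m$ sets,
$$\min_i\mathbb E\,s_{\min}(T_i)-\sqrt{2\log m}\le\mathbb E\,s_{\min}(T)\le\min_i\mathbb E\,s_{\min}(T_i). \tag{6.2}$$

In Steps 1–3 we assume that $w(T)\le(R+1)\sqrt m$. We take $\varepsilon$ small in terms of $\eta$, with $1/\varepsilon$ an integer.

**(Step 1: cells.)** The majorizing measure theorem [Tal14] provides nested partitions $\mathcal A_k$ of $T$ such that
$$|\mathcal A_k|\le2^{2^k},\qquad\sup_{t\in T}\sum_k2^{k/2}\operatorname{diam}A_k(t)\le Cw(T).$$
Here $A_k(t)$ is the member of $\mathcal A_k$ that contains $t$.

For each $t$, stop at the first $k\ge\log_2m$ with $2^{k/2}\operatorname{diam}A_k(t)\le\varepsilon\sqrt m$. This happens within $CR/\varepsilon$ steps. We obtain a partition of $T$ into at most $e^{Mm}$ cells $C_j$, where $M=M(R,\varepsilon)$. Their diameters satisfy $d_j\le\varepsilon$ and, for large $m$,
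$$\sum_j\exp(-\varepsilon^2m/d_j^2)\le\sum_{k\ge\log_2m}(2/e)^{2^k}\le1 .$$
By Gaussian concentration and a union bound, any $d_j$-Lipschitz functions $f_j$ of a standard Gaussian vector satisfy
$$\mathbb E\max_j|f_j-\mathbb Ef_j|\le C\varepsilon\sqrt m. \tag{6.3}$$

**(Step 2: the image of a cell is nearly a ball.)** This is a variant of the Dvoretzky–Milman theorem. Choose $t_j\in C_j$ and put $w_j=w(C_j)$. Let $f_j(G)$ be the Hausdorff distance between $G(C_j-t_j)$ and the centered ball of radius $w_j$ in $\mathbb R^m$. It is a $d_j$-Lipschitz function of $G$. We claim that
$$\mathbb Ef_j\le C\varepsilon\sqrt{m\log(R/\varepsilon)}. \tag{6.4}$$

For one inclusion, Chevet's inequality gives $\mathbb E\sup_{t\in C_j}\|G(t-t_j)\|\le w_j+\varepsilon\sqrt m$, and this supremum has standard deviation at most $\varepsilon$.

For the other, fix a point $z=\lambda w_je$ with $\|e\|=1$ and $\lambda\in[0,1]$. Let $g=\lambda G^\top e+\sqrt{1-\lambda^2}\,g'$, where $g'$ is an independent standard Gaussian vector. Let $t$ maximize $\langle g,\cdot\rangle$ over the closure of $C_j-t_j$. Both $G^\top e-\lambda g$ and $(I_m-ee^\top)G$ are independent of $g$, so $\mathbb E\|Gt-z\|\le3\varepsilon\sqrt m$.

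Gaussian concentration of $\operatorname{dist}(z,G(C_j-t_j))$, with a union bound over an $\varepsilon\sqrt m$-net of the ball, now proves (6.4). By (6.3) and (6.4), for small $\varepsilon$,
$$\mathbb E\max_j\big|s_{\min}(C_j)-(\|Gt_j\|-w_j)_+\big|\le\eta\sqrt m. \tag{6.5}$$

**(Step 3: reduction to the centers.)** Divide the cells into a bounded number of groups. Within a group we require
$$\rho-\varepsilon\le\|t_j\|\le\rho,\qquad|w_j-w|\le\varepsilon\sqrt m,$$
for some $\rho\in[\varepsilon,1]$ and $w\ge0$.

The points $t_j'=(t_j,\sqrt{\rho^2-\|t_j\|^2})$ lie on the sphere of radius $\rho$ in $\mathbb R^{n+1}$, and $\|t_j'-(t_j,0)\|\le\sqrt{2\varepsilon}$. For a set $\mathcal I$ of indices in one group, put $T_{\mathcal I}=\bigcup_{j\in\mathcal I}C_j$ and $T'_{\mathcal I}=\{t_j':j\in\mathcal I\}$. By (6.5),
$$\big|\mathbb E\,s_{\min}(T_{\mathcal I})-(\mathbb E\,s_{\min}(T'_{\mathcal I})-w)_+\big|\le C\eta\sqrt m. \tag{6.6}$$

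In (1.4) we may restrict $u$ to the unit ball, by projection. For $\gamma\le\Gamma\sqrt m$, replacing $t\in C_j$ by $t_j'$ then changes the penalty by at most $C\Gamma\sqrt{\varepsilon m}$. Apply (6.3) to the functions $\sup_{t\in C_j}\langle t-t_j,B_1\rangle$. For small $\varepsilon$ and large $m$, this gives
$$|W_\gamma(T_{\mathcal I})-W_\gamma(T'_{\mathcal I})-w|\le\eta\sqrt m .$$
Since $|\rho(T_{\mathcal I})-\rho|\le2\varepsilon$, Lemma 2.3 yields
$$\big|\mathsf p(T_{\mathcal I})-(\mathsf p(T'_{\mathcal I})-w)_+\big|\le C\eta\sqrt m. \tag{6.7}$$

After rescaling by $\rho$, Proposition 6.2 applies to the centers $t_j'$ of each group. By (6.6) and (6.7), statements (1) and (2) hold for the union of the cells in each group. By (6.2) and the monotonicity of $\mathsf p$, they hold for $T$. The combined cover has $O(\sqrt m)$ members, hence at most $m$ for large $m$.

**(Step 4: sets of large width.)** By Lemma 2.3, every subset $A$ of the unit ball with $w(A)\ge(R-1)\sqrt m$ satisfies $\mathsf p(A)\le\eta\sqrt m$. Thus (1) is trivial when $w(T)>(R+1)\sqrt m$.

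For (2), note that adding one point to a set raises its width by at most 1. So $T$ has a finite subset $T'$ with $R\sqrt m\le w(T')\le R\sqrt m+1$. Apply (2) to $T'$. By Gaussian concentration, some member of the resulting cover has width at least $(R-1)\sqrt m$. Therefore
$$\mathbb E\,s_{\min}(T)\le\mathbb E\,s_{\min}(T')\le C\eta\sqrt m,$$
and the trivial cover of $T$ satisfies (2). This completes the proof of Theorem 2.1. ∎

## 7. Remaining proofs

### 7.1. Proof of Lemma 2.3

(1) Homogeneity follows from $W_\gamma(cT)=cW_{c\gamma}(T)$ and $D_m(c\rho,\gamma)=cD_m(\rho,c\gamma)$. The bounds on $W_\gamma$ follow by dropping the penalty, or by taking $u$ constant.

For $\rho>0$, the optimal $\lambda$ in (1.5) is at most $\sqrt m/\rho$. Hence $\partial_\rho D_m=\lambda\rho\le\sqrt m$. For continuity in $\gamma$, restrict $u$ to the unit ball in (1.4), and shift $\lambda$ by $\|\gamma-\tilde\gamma\|_{L^1}$ in (1.5). Monotonicity is immediate.

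(2) Given $\gamma$, let $s_1=1\wedge\inf\{s:\gamma(s)>\Gamma\sqrt m\}$. Put $\tilde\gamma(s)=\sqrt{s_1}\,\gamma(s_1s)$ for $s<1$. Choosing $t$ at time $s_1$, and setting $u=t$ afterwards, gives $W_\gamma(T)\ge\sqrt{s_1}\,W_{\tilde\gamma}(T)$.

Replacing $\lambda$ by $\lambda+\eta\sqrt m$ in (1.5) gives
$$D_m(\rho,\gamma)\le\sqrt{s_1}\,D_m(\rho,\tilde\gamma)+\frac{\eta\sqrt m}2+\frac{\sqrt m}{2\Gamma}\log\Big(1+\frac\Gamma\eta\Big).$$
It remains to take $\Gamma$ large.

(3) By exhaustion, we may assume that $T$ is finite. Use (4.2) and (4.3), which do not require unit vectors, with
$$a\equiv\beta,\qquad x=\gamma/\beta,\qquad\varphi(t)=-\beta\bar\gamma(1)\|t\|^2/2 .$$
They give $F\le\beta W_\gamma(T)+\log|T|$. In any filtration, (4.2) also gives $S\le F/\beta+\int\langle\nabla\Phi,dB\rangle$. Since $\|\nabla\Phi\|\le1$, the claim follows on letting $\beta\to\infty$. ∎

### 7.2. Proof of Theorem 2.2

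Let $g\sim\mathcal N(0,I_m)$ be independent of $(X,\xi)$. By rotation invariance of $X$, replacing $\xi$ by $\|\xi\|g/\|g\|$ does not change the law of the process $\mu\mapsto\|Y-X\mu\|$. This vector differs from $\sigma g$ by $o_P(\sqrt m)$.

Moreover $\sigma g-X(\mu-\mu_0)=G(\mu-\mu_0,\sigma)$, where $G=[-X,\ g]$ is standard Gaussian. Statement (1) now follows from Theorem 2.1, scaling and Gaussian concentration.

The condition in (2) is sufficient by (1). If it fails for some $\eta$, then along a subsequence a near minimizer over $\{\mu\in K:|\|\mu-\mu_0\|-r_m|\ge\eta\}$ is also a near minimizer over $K$. So the condition is necessary. ∎

### 7.3. Proof of Theorem 3.1

Write $U_j=\sqrt n\mu_{0,j}$ and $Z_j=\sqrt n\mu_j$. We condition on $\mu_0$ and use the law of large numbers for $(U_j)$.

We first reduce to bounded sets. This is needed only for best subset selection. A Gaussian $m\times k$ matrix with $k\le\kappa n$ has smallest singular value below $c\sqrt m$ with probability at most $(Cc)^{m-k+1}$, where $C$ depends on $\kappa/\alpha$ [CD05]. A union bound over supports gives, for small $c$ and with high probability, $\|X\mu\|\ge c\sqrt m\|\mu\|$ on $K$. All near minimizers are therefore bounded with high probability. So we may intersect $K$ with a ball of large fixed radius around $\mu_0$.

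We identify subsets of $K$ with their images under $\mu\mapsto(\mu-\mu_0,\sigma)$, which does not change $W_\gamma$. For the exponent $\sqrt n\gamma$ and the predictor $u/\sqrt n$, the bracket in (1.4) at the point $\mu$ equals
$$n^{-1/2}\sum_j\Big[Z_jB_{1,j}-\frac12\int\gamma\,(Z_j-u_j)^2\Big]. \tag{7.1}$$
Also $D_m(\rho,\sqrt n\gamma)=\sqrt n\,D_{m/n}(\rho,\gamma)$.

Fix $\eta>0$. The proof of Lemma 2.3(2) applies equally to $w_\gamma(\nu)$. At a cost $O(\eta)$, we may thus restrict to uniformly bounded $\gamma$ in both the scalar and the $n$-dimensional formulas.

*Upper bound on the residual.* Fix $\nu\in\mathcal V$. By an $L^2$ approximation, we may assume that $Z$ is bounded and, for best subset selection, that $\mathbb P(Z\ne0)<\kappa$. Draw $Z_j\sim\nu(\cdot|U_j)$ independently. With probability tending to one, $Z/\sqrt n$ lies in $K_{[0,r(\nu)+\eta]}$.

In any cover of this set by $m$ sets, some member $A$ therefore contains $Z/\sqrt n$ with probability at least $1/(2m)$.

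Let $\gamma$ belong to a finite $L^1$-net of the allowed exponents. Run independent copies of an $\eta$-optimal scalar strategy for $w_\gamma(\nu)$ with bounded $u$, conditioned on $U=U_j$. This leaves the law of $Z$ unchanged. The summands in (7.1) are independent and sub-Gaussian. So (7.1) exceeds $\sqrt n(w_\gamma(\nu)-2\eta)$ outside an event of exponentially small probability.

Lemma 2.3(3) then forces
$$W_{\sqrt n\gamma}(A)\ge\sqrt n\,(w_\gamma(\nu)-2\eta)-C\sqrt{\log m}.$$
By Theorem 2.2(1),
$$n^{-1/2}\min_K\|Y-X\mu\|\le\sup_\gamma\Big[D_\alpha\big(\sqrt{\sigma^2+r(\nu)^2},\gamma\big)-w_\gamma(\nu)\Big]_++C\eta+o_P(1).$$
The infimum of the first term over $\nu$ is $\Psi_*$.

*Lower bound on the residual.* Choose a finite-valued quantizer $U\mapsto\bar U$ with small $L^2(P_0)$ error. For a finite alphabet, let $\bar Z=Z$. For best subset selection, obtain $\bar Z$ by clipping $Z$ to $[-M,M]$ and rounding towards zero on a fine grid.

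Partition the bounded constraint set by the empirical law of $(\bar U_j,\bar Z_j)$, and by the value of $\|\mu-\mu_0\|$ to accuracy $\eta$. There are polynomially many pieces in $n$.

Fix a piece $A$ and put $r_A=\inf_A\|\mu-\mu_0\|$. Take any strategy for $A$, and select a uniformly random coordinate $j$ at time zero. Also at time zero, generate $U\sim P_0$ from $\bar U_j$ by an optimal $L^2$ coupling.

The law $\nu_A$ of $(U,\bar Z_j)$ belongs to $\mathcal V$, and depends on $A$ but not on the strategy. Clipping is a contraction. Hence $r(\nu_A)\le r_A+\eta$ when $M$ is large and both quantizers are fine.

Clip the predictor as well. Clipping does not increase the penalty in (7.1). Its effect on the linear term is at most
$$\|Z_j\|_{L^2}\,\big\|B_{1,j}\mathbf 1_{\{|Z_j|>M\}}\big\|_{L^2},$$
which tends to zero uniformly as $M\to\infty$. For fixed $M$, the effect of rounding vanishes with the mesh. Thus, for all the allowed $\gamma$,
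$$n^{-1/2}W_{\sqrt n\gamma}(A)\le w_\gamma(\nu_A)+\eta .$$
It follows that $n^{-1/2}\mathsf p(A)\ge\Psi(r_A+\eta)-C\eta-o(1)$.

Apply Theorem 2.1(1), Gaussian concentration and a union bound over the pieces. With probability tending to one, every $\mu$ in the bounded constraint set satisfies
$$n^{-1/2}\|Y-X\mu\|\ge\inf\big\{\Psi(r):\big|r-\|\mu-\mu_0\|\big|\le\eta\big\}-C\eta .$$
Together with the upper bound, this proves both assertions. ∎

### 7.4. Proof of Corollary 3.2

Apply Theorem 3.1 with $\mathsf A=\{\pm1\}$, $P_0=\delta_0$ and $\sigma=0$. Every $\nu\in\mathcal V$ has $r(\nu)=1$ and $w_\gamma(\nu)\le W_\gamma(\{\pm1\})$.

For the symmetric law, equality holds for all $\gamma$: multiply $(B,u,Z)$ by an independent random sign chosen at time zero. Finally, (4.3) in the limit used in Section 7.1 gives $W_\gamma(\{\pm1\})=\Phi_\gamma(0,0)-\frac12\int\gamma$. ∎

## References

[AC15] A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).

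[ALMT14] D. Amelunxen, M. Lotz, M. B. McCoy and J. A. Tropp, Living on the edge: phase transitions in convex programs with random data, *Inf. Inference* 3 (2014).

[ASS03] M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington–Kirkpatrick spin-glass model, *Phys. Rev. B* 68 (2003).

[BKM+19] J. Barbier, F. Krzakala, N. Macris, L. Miolane and L. Zdeborová, Optimal errors and phase transitions in high-dimensional generalized linear models, *Proc. Natl. Acad. Sci. USA* 116 (2019).

[BMS19] A. Bereyhi, R. R. Müller and H. Schulz-Baldes, Statistical mechanics of MAP estimation: general replica ansatz, *IEEE Trans. Inform. Theory* 65 (2019).

[CD05] Z. Chen and J. J. Dongarra, Condition numbers of Gaussian random matrices, *SIAM J. Matrix Anal. Appl.* 27 (2005).

[Cha14] S. Chatterjee, A new perspective on least squares under convex constraint, *Ann. Statist.* 42 (2014).

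[DF84] P. Diaconis and D. Freedman, Asymptotics of graphical projection pursuit, *Ann. Statist.* 12 (1984).

[EMS21] A. El Alaoui, A. Montanari and M. Sellke, Optimization of mean-field spin glasses, *Ann. Probab.* 49 (2021).

[Gor88] Y. Gordon, On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$, *Lecture Notes in Math.* 1317 (1988).

[Gue03] F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).

[GZ22] D. Gamarnik and I. Zadik, Sparse high-dimensional linear regression. Estimating squared error and a phase transition, *Ann. Statist.* 50 (2022).

[Han23] Q. Han, Noisy linear inverse problems under convex constraints: exact risk asymptotics in high dimensions, *Ann. Statist.* 51 (2023); arXiv:2201.08435.

[HS23] B. Huang and M. Sellke, A constructive proof of the spherical Parisi formula, preprint (2023).

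[JT16] A. Jagannath and I. Tobasco, A dynamic programming approach to the Parisi functional, *Proc. Amer. Math. Soc.* 144 (2016).

[Led01] M. Ledoux, *The Concentration of Measure Phenomenon*, American Mathematical Society, 2001.

[Leh13] J. Lehec, Representation formula for the entropy and functional inequalities, *Ann. Inst. Henri Poincaré Probab. Stat.* 49 (2013).

[Mou21] J.-C. Mourrat, Nonconvex interactions in mean-field spin glass models, *Probab. Math. Phys.* 2 (2021).

[Mou23] J.-C. Mourrat, Un-inverting the Parisi formula, preprint (2023).

[NOOK16] Y. Nakanishi-Ohno, T. Obuchi, M. Okada and Y. Kabashima, Sparse approximation based on a random overcomplete basis, *J. Stat. Mech.* (2016).

[OT18] S. Oymak and J. A. Tropp, Universality laws for randomized dimension reduction, with applications, *Inf. Inference* 7 (2018).

[Pan13] D. Panchenko, *The Sherrington–Kirkpatrick Model*, Springer, 2013.

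[Sha26] Z. Shang, On the instance-specific sharp rates for constrained least squares estimators in the sequence model, arXiv:2611.11959.

[Sto13] M. Stojnic, Lifting/lowering Hopfield models ground state energies, preprint (2013).

[Sto23] M. Stojnic, Fully lifted random duality theory, preprint (2023).

[TAH18] C. Thrampoulidis, E. Abbasi and B. Hassibi, Precise error analysis of regularized $M$-estimators in high dimensions, *IEEE Trans. Inform. Theory* 64 (2018).

[Tal06] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).

[Tal14] M. Talagrand, *Upper and Lower Bounds for Stochastic Processes*, Springer, 2014.
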